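\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\P{\mathcal{P}}
\def\S{\mathcal{S}}
\def\G{\mathcal{G}}
\def\m{\mathfrak{m}}
\def\e{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\renewenvironment{proof}{\noindent {\bf Proof.}}{\hfill\qed\\ }
\newenvironment{proofof}[1]{\noindent {\bf Proof of #1.}}{\hfill\qed\\ }

\title{Periodic billiard orbits in polygons with right angles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Periodic billiard orbits are dense in the phase space of every $n$-gon with at least $(n-1)/2$ right angles. Nothing is assumed about the other angles or the lengths of the sides. If the polygon is irrational, then for each $\delta>0$ a single periodic orbit is $\delta$-dense. Periodic orbits are also dense in every centrally symmetric hexagon.
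\end{abstract}
\maketitle

\section{Introduction}

The billiard flow of a polygon $Q$ describes a particle which travels through $Q$ at unit speed and is reflected elastically by the sides. An orbit which runs into a vertex ends there. The polygon is \emph{rational} if all angles between its sides are rational multiples of $\pi$, and \emph{irrational} otherwise.

In a rational polygon, Masur proved that the directions of periodic orbits are dense \cite{Ma}, and Boshernitzan, Galperin, Kr\"uger and Troubetzkoy proved that the orbits themselves are dense in the phase space \cite{BGKT}. Much less is known for irrational polygons. A recent preprint of Forni asserts that each of them has at least one periodic orbit \cite{F}. Density was first obtained by Troubetzkoy, for the right triangles whose smaller angle lies between $\pi/6$ and $\pi/4$ \cite{T1}, and then for all right triangles \cite{T2}. Like the earlier work of Cipra, Hanson and Kolan \cite{CHK}, his proofs follow the orbits perpendicular to a side. They rely on the invariant surface being a chain of rhombi indexed by one integer. No such description is available when there are several independent irrational angles.

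In this article we show that \emph{periodic orbits are dense in every $n$-gon with at least $(n-1)/2$ right angles} (Theorem \ref{main} and Corollary \ref{examples}). The case $n=3$ is that of right triangles. For larger $n$ the number of rationally independent angles can be as large as we like, and there is no genericity or Diophantine condition.

We work with the orbits which join two right-angled corners. We prove that \emph{the closure of the set of their directions has positive measure} (Theorem \ref{connections}) by estimating a complex Monge--Amp\`ere mass from above and from below. Density follows because \emph{almost every orbit issuing from a corner is dense} (Proposition \ref{rays}).

\section{Statement of results}

Call a vertex \emph{removable} if its angle is $\pi/m$ for an integer $m$, and \emph{even} if moreover $m$ is even. Call all other vertices \emph{singular}. Let $\P$ be twice the sum of the angles at the even vertices, and $\S$ twice the sum of the angles at the singular vertices.

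\begin{theorem}\label{main}
If $3\P>\S$, then periodic billiard orbits are dense in the phase space of $Q$. If in addition $Q$ is irrational, then for every $\delta>0$ there is a periodic orbit which is $\delta$-dense in the phase space.
\end{theorem}

\begin{corollary}\label{examples}
Periodic orbits are dense in the phase space of each of the following simply connected polygons:
\begin{enumerate}
\item an $n$-gon with at least $(n-1)/2$ right angles;
\item a polygon all but two of whose angles are multiples of $\pi/2$;
\item a quadrilateral with a right angle and another removable vertex;
\item a centrally symmetric quadrilateral or hexagon.
\end{enumerate}
\end{corollary}

For instance, (1) covers all pentagons with two right angles, and all hexagons and heptagons with three.

The proofs take place on a \emph{flat surface}, by which we mean a closed, connected, oriented Euclidean surface $M$ with finitely many cone points. Call $M$ \emph{irrational} if its holonomy group, a subgroup of $SO(2)$, is infinite. A cone point is removable if its angle is $2\pi/m$, even if moreover $m$ is even, and singular if it is not removable. Let $\P$ and $\S$ be the sums of the cone angles at the even and at the singular points. The double of an irrational polygon is an irrational flat surface with the same $\P$ and $\S$, and its geodesics project to the billiard orbits.

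Geodesics extend continuously through removable points, and at an even point they turn back on themselves. A \emph{connection} is a geodesic segment from an even point to an even point. The directions at a cone point form a circle whose length is the cone angle, so the directions at even points have total measure $\P$.

\begin{theorem}\label{connections}
On an irrational flat surface, the initial directions of the connections form a set whose closure has measure at least $\P-\S/3$.
\end{theorem}

The factor $3$ was suggested by the formula of Eskin, Kontsevich and Zorich for quadratic differentials \cite{EKZ}, in which a cone angle $k\pi$ has weight $k-4/k$. This weight is $-3$ for $k=1$ and close to $k$ for large $k$. The proof is modelled on Arakelov's theorem that the relative canonical class of a family of curves has nonnegative square \cite{Ar}. Both results concern compact surfaces, and we use neither.

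\begin{proposition}\label{rays}
On an irrational flat surface, almost every geodesic ray issuing from a given cone point is dense in the unit tangent bundle.
\end{proposition}

A recent preprint proves that the billiard flow of every irrational triangle is ergodic \cite{O}. Ergodicity does not cover the rays in Proposition \ref{rays}, which form a null set, so we give a direct proof. It uses Fourier series in the angle and Cauchy--Riemann operators, tools which Forni and Moll applied to these surfaces in \cite{FM}.

\section{Definitions and proofs}

Fix an irrational flat surface $M$. It has a singular point, since otherwise it would be a Euclidean orbifold and its holonomy would be finite. Let $E$ be the unit tangent bundle over the complement of the singular points. Near a point of angle $2\pi/m$ we take $E$ to be the quotient of $(\text{disc})\times S^1$ by the cyclic group of order $m$. Then $E$ is a $3$-manifold. It has charts given by a point of the plane and an angle $\omega$, and a finite measure $\mu$, the product of area and $d\omega$.

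For $\xi=(x,y)\in\R^2$ let $T_\xi$ be parallel transport along the straight segment with component $y$ along the vector and component $x$ across it. It is defined unless the segment meets a singular point, and $T_{(0,t)}$ is the geodesic flow. The orbits of these maps are the \emph{leaves} of $E$. They are translation surfaces, given locally by $\omega=\text{const}$.

The measure $d\omega$ is the same in all charts, so measures on the leaves can be integrated against it. All integrals over $E$ include this integration. A partition of unity shows that we may integrate by parts along the leaves when supports are compact.

Let $\iota$ reverse the vectors, so that $\iota T_\xi=T_{-\xi}\iota$. Its fixed points are the vectors at the even points. We call them \emph{poles}.

We begin with Proposition \ref{rays}. Fix a nonempty open set $U\subset E$. Choose a flat disc in $M$ with Euclidean coordinates, a segment $J$ in it, and an arc $I$ of angles, such that $J\times(I+\theta)\subset U$ for all small $\theta$. Delete from $E$ the vectors at cone points. For each $\omega\in I$ add a plane $\R^2\times\{\omega\}$, slit both this plane and $(\text{disc})\times\{\omega\}$ along $J$, and glue the two slits crosswise. Call the result $\hat E$. Its leaves are translation surfaces, whose \emph{vertices} lie over the cone points of $M$ and at the ends of the slits. The maps $T_\xi$ are defined almost everywhere on $\hat E$ and preserve the measure $\mu$, which is extended to the planes in the obvious way.

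Let $e_\theta$ be the direction making the angle $\theta$ with the vector. Let $\partial_1,\partial_2$ be the derivatives in the directions $e_0,e_{\pi/2}$, and $X,Y$ those in the directions $e_\theta,e_{\theta+\pi/2}$. Norms below are $L^2$ norms for $\mu$ or for $\mu\times d\theta/2\pi$.

\begin{lemma}\label{fourier}
Let $f(z,\theta)$ be a bounded real Borel function on $\hat E\times S^1$. Suppose that, uniformly in $\theta$, it is Lipschitz along the leaves, is equal to a fixed constant near the vertices, and vanishes outside a set of finite measure. Then its mean $f_0$ over $\theta$ satisfies, for every $A>0$,
$$\|\nabla f_0\|^2\le A\|Xf\|^2+A^{-1}\|Yf\|^2 .$$
\end{lemma}

\begin{proof}
Write $f=\sum f_ne^{in\theta}$ and $\partial=\frac12(\partial_1-i\partial_2)$. Small translations preserve $\mu$ and commute away from the vertices. Taking difference quotients we get $\langle\partial_1f_n,\partial_2f_n\rangle=\langle\partial_2f_n,\partial_1f_n\rangle$. Hence $\|\partial f_n\|^2=\|\bar\partial f_n\|^2$. Call this number $a_n$. It tends to $0$ by Bessel's inequality. We have
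$$(Xf)_n=\partial f_{n-1}+\bar\partial f_{n+1},\qquad (Yf)_n=i(\partial f_{n-1}-\bar\partial f_{n+1}),$$
so $a_{n-1}-a_{n+1}\le\|(Xf)_n\|\,\|(Yf)_n\|$. Sum over the odd $n>0$. Since $Xf$ and $Yf$ are real, their modes $n$ and $-n$ have equal norms, and we obtain $\frac14\|\nabla f_0\|^2=a_0\le\frac12\|Xf\|\,\|Yf\|$.
\end{proof}

\begin{proofof}{Proposition \ref{rays}}
A \emph{prong} is a maximal straight ray in $\hat E$ issuing from a vertex. The prongs in the direction $e_\theta$ have a finite $d\omega$-measure $\Theta$ which does not depend on $\theta$. A prong \emph{escapes} if it goes to infinity in one of the planes. Let $\nu\le2\Theta$ be the mean over $\theta$ of the measure of the escaping prongs with directions $\pm e_\theta$. We will show that $\nu=2\Theta$.

Let $A\ge1$. Give the length $(h^2/A^2+b^2)^{1/2}$ to a vector with components $h$ along $e_\theta$ and $b$ across it. Let $\rho(z,\theta)$ be the resulting distance from $z$ to the vertices of its leaf.

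Suppose that $z$ lies in one of the planes and that $\rho(z,\theta)<r$. Ignoring null sets, we assume that $e_\theta$ is not parallel to $J$ and that $z$ is not on the line of $J$. We claim that some escaping prong with direction $\pm e_\theta$ leaves $J$, at a point $c$, into the half plane containing $z$, and that the components of $z-c$ satisfy
\begin{equation}\label{ellipse}
A^{-2}(|h|-|J|)_+^2+b^2<r^2 .
\end{equation}
To see this, take a shortest segment from $z$ to a vertex $v$. If it stays in the plane, then $v$ is an end of $J$ and we use one of its prongs. Otherwise it crosses $J$ at a point $z'$. Develop the segment, and let $z''$ be the projection of $v$ along $e_\theta$ to the line of $J$. If an end of $J$ lies on $[z',z'']$, use one of its prongs. If not, sweep the triangle $z'z''v$ by segments parallel to $e_\theta$, starting from $z'$. Either an earlier segment meets a vertex, or the last one ends at $v$. This gives a prong through a point $c\in[z',z'']$. In the direction across $e_\theta$ the point $c$ lies between $z$ and $v$, and $|c-z'|\le|J|$. The claim follows.

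The part of a half plane defined by \eqref{ellipse} has area $O(A)$ uniformly, and area $(\frac\pi2r^2+o(1))A$ as $A\to\infty$. The part of $\hat E$ outside the planes has finite measure. So by dominated convergence the mean $V(r)$ over $\theta$ of $A^{-1}\mu\{\rho<r\}$ satisfies $\limsup_{A\to\infty}V(r)\le\frac\pi2\nu r^2$.

Fix $r_0$ so small that the $r_0$-neighbourhoods of the vertices are disjoint cones. For $L\ge1$ put $f=\min\{L,\log^+(r_0/\rho)\}$. Since $A^2|X\rho|^2+|Y\rho|^2\le1$, Lemma \ref{fourier} gives
\begin{equation}\label{upper}
\|\nabla f_0\|^2\le \frac{V(r_0)}{r_0^2}+2\int_{r_0e^{-L}}^{r_0}\frac{V(r)}{r^3}\,dr\le\pi\nu L+O(1),
\end{equation}
where $A=A(L)$ is chosen large enough.

Let $L\to\infty$. The functions $f_0/L$ take values in $[0,1]$, and their gradients tend to $0$ in $L^2$. Hence any weak-$*$ limit is invariant under all $T_\xi$. By \eqref{ellipse}, the set $\{\rho<r\}$ meets a bounded part of the planes in measure $O(r)$, uniformly in $A$. So the limit vanishes on the planes. On the rest of $\hat E$ it is invariant under parallel transport along paths avoiding $J$. The holonomy group is dense in $SO(2)$, so the limit is constant there, and crossing the slits shows that the constant is $0$. Thus $f_0/L\to0$ in $L^1$ on sets of finite measure. In particular there is a radius $r_1\in(r_0/2,r_0)$, depending on $L$, such that $f_0/L$ has mean $o(1)$ on the circles of radius $r_1$ about the vertices.

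Since $\rho$ is at most the Euclidean distance to the vertices, $f_0=L$ on the circles of radius $r_0e^{-L}$. Along each radius, Cauchy--Schwarz gives $\int|\partial_rf_0|^2r\,dr\ge(L-f_0(r_1))^2/L$. The radii have total measure $2\pi\Theta$, so $\|\nabla f_0\|^2\ge(2\pi\Theta-o(1))L$. Together with \eqref{upper} this shows that $\nu=2\Theta$.

Therefore we can fix a small $\theta$ for which almost every prong in the direction $e_\theta$ escapes. Until it first crosses a slit, a prong over a cone point of $M$ projects to a geodesic ray of $M$. At the crossing this ray is in $J\times(I+\theta)\subset U$. So almost every ray from a cone point meets $U$. Now let $U$ run through a countable base.
\end{proofof}

We turn to Theorem \ref{connections}. For $0<\e<1$ let
$$B=\{\tau=s+i\kappa:\ |s|<\e/2,\ 0<\kappa<\e/2\}.$$
If $(x,y)$ are flat coordinates on a leaf and $\tau\in B$, put $\zeta=x+\tau y$. Let $d(z,\tau)$ be the distance from $z\in E$ to the singular points in the metric $|d\zeta|$ of its leaf.

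The leaves of $E/\iota$ are flat surfaces with cone angle $\pi$ at the poles, and their charts differ by maps $\xi\mapsto\pm\xi+c$. We write $\Pi$ for the topological universal cover of such a leaf. It is homeomorphic to the plane. Call a pole $p$ \emph{$\e$-good} if
\begin{itemize}
\item[(i)] for $\tau\in B$ and $0<|x+\tau y|<d(p,\tau)$, the point $T_{(x,y)}p$ is not a pole, and
\item[(ii)] the rays from $p$ in the directions $(-\sigma,1)$, $|\sigma|<\e$, meet no further pole, and their lifts to $\Pi$ from a lift of $p$ have no other point in common.
\end{itemize}
The set $\G_\e$ of $\e$-good poles is closed, and it grows as $\e$ decreases.

\begin{lemma}\label{good}
Suppose that the pole $p$ is not in the closure of the set of initial directions of connections, and that its orbit is dense in $E$. Then $p$ is $\e$-good for all small $\e$.
\end{lemma}

\begin{proof}
The poles are discrete in each leaf, and the first hypothesis holds. Hence there is $c>0$ such that
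\begin{equation}\label{far}
|x|\ge c\quad\text{and}\quad|x|\ge c|y|
\end{equation}
whenever $(x,y)\ne0$ and $T_{(x,y)}p$ is a pole. For small $\e$ these vectors satisfy $|x+\tau y|\ge c/2$ on $B$. Being dense, the orbit of $p$ passes arbitrarily close to singular points, on both of its sides and at arbitrarily late times. One such passage shows that $d(p,\tau)<c/2$ on $B$ when $\e$ is small. This proves (i).

By \eqref{far} the rays in (ii) meet no pole when $\e$ is small. Since they have constant slope, each of them is a simple arc in $\Pi$. Suppose that two of them, $r_1$ and $r_2$, meet. Then suitable initial segments bound a compact disc $D\subset\Pi$, with corners at $p$ and at one other point.

We may assume that the angle of $D$ at the second corner is less than $\pi$. Indeed, otherwise $r_1$ continues into $D$. If it stayed there, a strip of fixed width around $r_1$ would be free of singular points. By compactness $r_1$ would come back arbitrarily close to itself with the same direction. Translating backwards along the strip, we see that it would come back arbitrarily close to $p$. But the cone angle at $p$ is $\pi$, so a line parallel to $r_1$ which passes close to $p$ crosses $r_2$ close to $p$. Thus $r_1$ leaves $D$, necessarily through $r_2$. It then cuts off a smaller disc with a corner at $p$, whose second angle is less than $\pi$.

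By Gauss--Bonnet, $D$ has exactly one interior pole $q$. The double cover of $D$ branched at $q$ is a parallelogram with centre $q$ and a vertex at $p$. Its sides at $p$ are $\ell_1(-\sigma_1,1)$ and $\pm\ell_2(-\sigma_2,1)$, where $\ell_j>0$ and $|\sigma_j|<\e$. Let $(x,y)$ be the vector from $p$ to $q$. The plus sign contradicts \eqref{far}. With the minus sign, $|x|\le\e(\ell_1+|y|)$, so \eqref{far} gives $\ell_1\ge c/(2\e)$ for small $\e$. The parallelogram contains the triangle with vertices $0$, $\ell_1(-\sigma_1,1)$ and $c|x|^{-1}(x,y)$. If this happened for arbitrarily small $\e$, a subsequence of these triangles would converge to a half strip of width $c$ along the orbit of $p$, with no singular point in its interior. We saw that there is no such half strip.
\end{proof}

From now on $\e$ is fixed. We write $C$ for constants which depend only on $M$ and $\e$. For a pole $p$ put $d_p=d(p,\tau)$.

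\begin{lemma}\label{discs}
Fix $\tau\in B$. If $p\in\G_\e$, the disc $|\zeta|<d_p$ centred at $p$ is embedded in its leaf, and its quotient by $\pm1$ is embedded in $\Pi$. The discs $|\zeta|<d_p/3$, $p\in\G_\e$, are pairwise disjoint.
\end{lemma}

\begin{proof}
Suppose that $T_\xi p=T_{\xi'}p$ for two vectors of the disc. Then $T_\xi p=\iota T_{-\xi'}p$. Translating to the midpoint of $\xi$ and $-\xi'$, we find that $T_{(\xi-\xi')/2}p$ is a pole, so $\xi=\xi'$ by (i). This proves the first sentence. If the small discs about $p$ and $q$ meet and $d_q\le d_p$, then $q$ lies in the large disc about $p$, and (i) applies again.
\end{proof}

The coordinates $(\tau,\zeta)$ make the product of a leaf and $B$ into a complex surface, since a change of flat chart adds to $\zeta$ an affine function of $\tau$. Plurisubharmonicity on $E\times B$ refers to these surfaces. We normalize $dd^c$ so that $dd^c\log|\zeta|$ is the unit mass in one variable, and we write $dA$ for area on $B$. Products of currents are those of Bedford and Taylor \cite{BT}. For locally bounded plurisubharmonic functions they are positive, local, and continuous under decreasing limits. Put
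$$G=-\log d,\qquad G_p(\tau)=G(p,\tau),$$
and let $\m_\tau$ be the measure $dd^cG(\cdot,\tau)$ on $E$.

\begin{lemma}\label{G}
The function $G$ is continuous and plurisubharmonic, and $G\ge-C$. Moreover:
\begin{enumerate}
\item $\m_\tau$ has total mass $\S$, and $\m_\tau\{G\le a\}\le C\kappa e^{2a}$;
\item $G\le C+|\log\kappa|$ at the poles and on the support of $\m_\tau$;
\item $dG\wedge d^cG\wedge dd^cG\le C\kappa^{-2}\,dA\wedge dd^cG$.
\end{enumerate}
\end{lemma}

\begin{proof}
The largest disc about a point which is free of singular points has finitely many of them on its boundary, say at $(x_j,y_j)$. Put $\eta_j=\zeta-x_j-\tau y_j$ and $G_j=-\log|\eta_j|$. Locally $G=\max_jG_j$, and each $G_j$ is pluriharmonic. So $G$ is plurisubharmonic. We have $C^{-1}\kappa|\xi|\le|\zeta|\le2|\xi|$. This gives $d\le C$. It also shows that where $d<\kappa/C$ there is no pole and only one $G_j$, which proves (2).

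For each direction, the rays which leave the singular points in that direction have measure $\S$. So the flux of $G$ through small circles about these points shows that $\m_\tau(E)=\S$. In the metric $|d\zeta|$ the area of $E$ is $\kappa\mu(E)$, and $|\nabla G|=e^G$ almost everywhere. Integrate by parts against a function of $G$ which falls linearly from $1$ at $G=a$ to $0$ at $G=a+1$. This gives the bound in (1).

To prove (3), let $Z=\partial_\tau+y\,\partial_\zeta$, so that $Z\eta_j=\kappa^{-1}\operatorname{Im}\eta_j$. Then $2\partial_\zeta G_j=-1/\eta_j$ and $2ZG_j=-\kappa^{-1}\operatorname{Im}\eta_j/\eta_j$. Locally $d\le|\eta_j|\le2d$. For $\alpha=\partial(G_j-G_k)$ we get
$$|\partial_\zeta G_j|\le d^{-1},\qquad|ZG_j|\le\kappa^{-1},\qquad|\alpha(Z)|\le2d\kappa^{-1}|\alpha(\partial_\zeta)|.$$
The last inequality comes from $|a/\bar a-b/\bar b|\le2|a-b|/|a|$ with $a=1/\eta_j$, $b=1/\eta_k$. The smooth functions $G^{(n)}=n^{-1}\log\sum_je^{nG_j}$ decrease to $G$. The form $\partial G^{(n)}$ is a convex combination of the $\partial G_j$, and $dd^cG^{(n)}$ is a positive combination of the forms $i\alpha\wedge\bar\alpha$. Since $|(\partial G^{(n)}\wedge\alpha)(Z,\partial_\zeta)|\le C\kappa^{-1}|\alpha(\partial_\zeta)|$, the inequality (3) holds for $G^{(n)}$. Let $n\to\infty$.
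\end{proof}

We will measure Monge--Amp\`ere masses with the following weight. Fix a smooth $\psi(s,\kappa)\ge0$ with compact support in $(-\e/2,\e/2)^2$, independent of $\kappa$ for small $\kappa$, and with $\int\psi(s,0)\,ds=2\pi$. For small $\kappa_0>0$ let $\ell(\kappa)$ be smooth and convex, with $\ell=0$ for $\kappa\le\kappa_0$ and $\ell'=1$ for $\kappa\ge2\kappa_0$. Put $g=\ell\psi$. Then $g$ has compact support in $B$, we have $0\le g\le C\kappa$, and
$$dd^cg=\lambda-k\,dA .$$
Here $\lambda=(2\pi)^{-1}\ell''\psi\,dA$ is a probability measure on $\{\kappa\le2\kappa_0\}$, while $|k|\le C$ and $\int k\,dA=1$. Consequently, for a function $F$ on $B$ and a number $a$,
\begin{equation}\label{green}
|F+a|\le C(1+|\log\kappa|)\quad\Longrightarrow\quad\Big|\int F\,dd^cg-\int F\,d\lambda-a\Big|\le C .
\end{equation}
Now fix $0<\gamma<1/4$, and let $N$ be large in terms of $\gamma$. The constants $C$ do not depend on $\gamma$, $N$ or $\kappa_0$. The next lemma is our upper bound for the mass.

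\begin{lemma}\label{mass}
Let $\varphi$ be a Borel function on $E\times B$ which is plurisubharmonic. Suppose that $G\le\varphi\le G+\gamma N+C$ everywhere and that $\varphi=G$ on $\{G\ge N-1\}$. Then
$$\int_{\{G<N\}}g\,(dd^c\varphi)^2\le(\S+C\gamma)N+C/\gamma .$$
\end{lemma}

\begin{proof}
Over the support of $g$, the function $\varphi-G$ has compact support. So $dd^c\varphi(\cdot,\tau)$ has total mass $\S$, and
\begin{align*}
\int g\big[(dd^c\varphi)^2-(dd^cG)^2\big]&=\int(\varphi-G)\,dd^cg\wedge(dd^c\varphi+dd^cG)\\
&\le C\gamma N+C .
\end{align*}
It remains to treat $\varphi=G$. Choose a smooth, concave, nondecreasing $\phi$ with $\phi'=1$ on $(-\infty,N]$, $\phi=0$ on $[(1+\gamma)N,\infty)$ and $|\phi''|\le C/(\gamma N)$. Put $F(\tau)=\int\phi(G)\,d\m_\tau\le0$. Expanding $dd^c\phi(G)$ and integrating by parts, we get
$$\int g\,\phi'(G)(dd^cG)^2=\int F\,dd^cg+\int g\,|\phi''(G)|\,dG\wedge d^cG\wedge dd^cG .$$
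By Lemma \ref{G}, we can apply \eqref{green} with $a=-\S\phi(0)$. So the first term is at most $\S(1+\gamma)N+C$. By the same lemma, the second term is at most
$$\frac C{\gamma N}\int_0^1\min\{1,\kappa e^{4N}\}\,\frac{d\kappa}\kappa\le\frac C\gamma .$$
\end{proof}

For the lower bound we construct a function $\varphi$ which has a large mass near each good pole. For $\tau\in B$, regard $\Pi$ as a Riemann surface with local coordinate $\zeta$, or $\zeta^2$ at a pole. The function $G$ is subharmonic on $\Pi$. By the maximum principle, each component of $\{G<2N\}\subset\Pi$ is simply connected. Let $e^u|d\zeta|$ be its Poincar\'e metric, normalized to be $|dw|/(1-|w|^2)$ on the unit disc. The function $u$ is invariant under deck transformations, so it defines a Borel function on $\{G<2N\}\subset E\times B$. It equals $-\infty$ at the poles.

We use a theorem of Maitani and Yamaguchi \cite{MY} in the form given by Berndtsson \cite[Theorem 1.1]{Be}. \emph{If $K_\tau$ denotes the Bergman kernel of the slice over $\tau$ of a pseudoconvex domain in $\C^2$, then $\log K_\tau(w,w)$ is plurisubharmonic in $(\tau,w)$ or identically $-\infty$.}

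\begin{lemma}\label{psh}
The function $u$ is plurisubharmonic, and $u\le G+C$ on $\{G\le2N-1\}$.
\end{lemma}

\begin{proof}
Fix $\tau_0\in B$ and use it to identify $\Pi$ conformally with the unit disc or with $\C$. The complex structure belonging to $\tau$ has a Beltrami coefficient which depends holomorphically on $\tau$. Extend it by $0$ to $\C$. By Ahlfors and Bers \cite{AB}, the normalized solution $w_\tau$ of the Beltrami equation depends holomorphically on $\tau$. Cauchy's formula, along a loop which is fixed in the coordinates $(x,y)$, shows that $w_\tau$ is jointly holomorphic in $(\tau,\zeta)$. Thus $\Pi\times B$ is identified with a domain in $B\times\C$. This domain is pseudoconvex, because its complement is a union of holomorphic graphs over $B$. Hence its open subset $\{G<2N\}$ is pseudoconvex too. For the slices of this subset,
$$u=\tfrac12\log\big(\pi K_\tau(w,w)\big)+\log|\partial w/\partial\zeta|,$$
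so $u$ is plurisubharmonic. If $G\le2N-1$ at a point, the disc of radius $d/2$ about it maps holomorphically into $\{G<2N\}$. The Schwarz lemma gives the upper bound.
\end{proof}

The next lemma is where we use that a good pole sees no other pole.

\begin{lemma}\label{radius}
Let $p\in\G_\e$, and suppose that $G_p(\tau)\le N$. Put $\varrho=|\zeta|/d_p$, with $\zeta$ centred at $p$. For $\varrho\le1/3$,
$$G_p+\log\varrho-7\log N\le u\le G_p+\log\varrho+C .$$
\end{lemma}

\begin{proof}
Let $w$ map the component of $\{G<2N\}\subset\Pi$ containing $p$ conformally onto a disc $\{|w|<R\}$, with $w=(\zeta/d_p)^2+\cdots$ at $p$. The component contains the disc $\varrho<1-e^{-N}$. By Lemma \ref{discs}, $w$ is a univalent function of $(\zeta/d_p)^2$ there. The Schwarz lemma and Koebe's distortion theorem give $R\ge1/2$, and
$$|u-G_p-\log\varrho+\log R|\le C\qquad(\varrho\le1/3).$$
So it suffices to prove that $R\le CN^6$.

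Let $\Omega\subset\Pi$ be the component of $\{d>d_p/N^2\}$ which contains $p$. We claim that $\Omega$ is not contained in $\{|w|\le R/2\}$. Suppose that it is. Since $G<2N$ on $\{|w|<R\}$ and $G_p\ge-C$, Jensen's formula shows that $dd^cG$ has mass at most $CN$ on $\Omega$. The boundary of $\Omega$ consists of circular arcs, along which the normal derivative of $G$ is $N^2/d_p$. By Green's formula, $\partial\Omega$ has length at most $Cd_p/N$ in the metric $|d\zeta|$.

On the other hand, consider the rays in (ii). Their directions are $\tau-\sigma$, $|\sigma|<\e$, in the coordinate $\zeta$, so they fill an angle of at least $\pi/2$. They are disjoint and $\Omega$ has finite area, so almost all of them leave $\Omega$. They do so at distinct points, and only after travelling a distance of at least $d_p/2$. Hence $\partial\Omega$ has length at least $\pi d_p/4$. For large $N$ this is a contradiction, which proves the claim.

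There is therefore a path from $w=0$ to $|w|=R/2$ on which $G\le G_p+2\log N$. By Beurling's projection theorem \cite[Chapter 3]{A}, the harmonic measure at $w$ of the circle $|w|=R/2$, in the complement of this path, is at most $C(|w|/R)^{1/2}$. Hence
$$G(w)\le G_p+2\log N+CN(|w|/R)^{1/2}\qquad(|w|<R/2).$$
Now move from $p$ straight towards a nearest singular point, until $\varrho=1-1/(eN^2)$. At the point reached, $G=G_p+2\log N+1$, and $|w|\le CN^4$ by Koebe's growth theorem. So either $R\le2|w|\le CN^4$, or $1\le CN(N^4/R)^{1/2}$. In both cases $R\le CN^6$.
\end{proof}

\begin{proofof}{Theorem \ref{connections}}
Write $|\G_\e|$ for the measure of $\G_\e$. We will show that $3|\G_\e|\le\S$ for every $\e$. By Proposition \ref{rays} and Lemma \ref{good}, almost every pole outside the closure in the theorem belongs to $\G_\e$ for all small $\e$. So the theorem follows.

Put $u_1=(1-\gamma)u+\gamma N-C_0$. By Lemma \ref{psh} we can choose the constant $C_0$ so that $u_1<G$ on $\{N-1\le G\le2N-1\}$. Define $\varphi_1=\max\{u_1,G\}$ on $\{G<2N-1\}$, and $\varphi_1=G$ elsewhere. This function is plurisubharmonic.

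For $p\in\G_\e$ consider the tube $\{\varrho<1/3\}$ over $B$. These tubes are disjoint by Lemma \ref{discs}, they are locally finite in each leaf, and $|G-G_p|\le1$ on them. Put
\begin{gather*}
\Lambda=9\gamma^{-1}\log N,\qquad \beta_p=(1-\gamma)G_p+\gamma N-8\log N,\\
m_p=\beta_p+(1-2\gamma)\max\{\log\varrho,-\Lambda\}.
\end{gather*}
Since $\log\varrho=\log|\zeta|+G_p$ and $G_p$ is subharmonic, $m_p$ is plurisubharmonic. We have $m_p<\varphi_1$ for $1/4\le\varrho\le1/3$. Indeed, there $m_p\le\beta_p<u_1$ if $G_p\le N$, by Lemma \ref{radius}, while $m_p\le\beta_p<G$ on the whole tube if $G_p\ge N-2$.

Let $\varphi=\max\{\varphi_1,m_p\}$ in the tube of each $p\in\G_\e$, and $\varphi=\varphi_1$ outside the tubes. By what we have just seen, $\varphi$ is plurisubharmonic and equals $G$ on $\{G\ge N-1\}$. Also $G\le\varphi\le G+\gamma N+C$. So Lemma \ref{mass} applies to $\varphi$.

Put $b=(1-\gamma)N$, and consider the set
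$$\Gamma_p=\{\log\varrho=-\Lambda,\ G_p<b\}\subset\{G<N\}.$$
On $\Gamma_p$, Lemma \ref{radius} gives $m_p-u_1\ge\gamma\Lambda-8\log N-C$. Moreover $m_p-G\ge\gamma^2N-8\log N-\Lambda-1$. Both bounds are positive for large $N$. So $\varphi=m_p$ in a neighbourhood of $\Gamma_p$.

We compute the mass of $m_p$. Let $\alpha(\tau),\beta(\tau)$ be continuous subharmonic functions and let $c>0$. Then the Monge--Amp\`ere measure of $\max\{c\log|\zeta|+\alpha,\beta\}$ is carried by the set where the two terms are equal, and its projection to the $\tau$-plane is $c\,dd^c(\alpha+\beta)$. To check the second statement, we may assume that $\alpha,\beta$ are smooth. Put $t=c\log|\zeta|+\alpha-\beta$, and replace the maximum by $\beta+\chi(t)$, where $\chi$ is a convex smoothing of $t_+$. The Monge--Amp\`ere form of this function is
$$2\chi''(t)\,dt\wedge d^ct\wedge\big(\chi'(t)\,dd^c\alpha+(1-\chi'(t))\,dd^c\beta\big),$$
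and its integral over $\zeta$ is $c\,dd^c(\alpha+\beta)$. For $m_p$ we have $c=1-2\gamma$ and, up to constants, $\alpha=(2-3\gamma)G_p$ and $\beta=(1-\gamma)G_p$. Therefore
\begin{equation}\label{lower}
\int_{\{G<N\}}g\,(dd^c\varphi)^2\ge(1-2\gamma)(3-4\gamma)\int_{\G_\e}\int_{\{G_p<b\}}g\,dd^cG_p\,dp .
\end{equation}

To estimate the right side, choose a smooth, concave, nondecreasing $\phi$ with $\phi'=1$ on $(-\infty,b-1]$ and $\phi=0$ on $[b,\infty)$. Then $dd^c\phi(G_p)\le\phi'(G_p)\,dd^cG_p$. So the double integral in \eqref{lower} is at least $\int F\,dd^cg$, where $F(\tau)=\int_{\G_\e}\phi(G_p)\,dp$. By Lemma \ref{G}(2) and \eqref{green},
$$\int F\,dd^cg\ge(b-1)|\G_\e|-C+\int F\,d\lambda .$$
The discs of Lemma \ref{discs} are disjoint, and $E$ has area $\kappa\mu(E)$ in the metric $|d\zeta|$. So the good poles with $G_p(\tau)<N$ have measure at most $C\kappa e^{2N}$. It follows that $|F|\le CN\kappa e^{2N}$, and $\int F\,d\lambda\to0$ as $\kappa_0\to0$.

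Combining this with \eqref{lower} and Lemma \ref{mass}, we obtain
$$(1-2\gamma)(3-4\gamma)\big((1-\gamma)N|\G_\e|-C\big)\le(\S+C\gamma)N+C/\gamma .$$
Divide by $N$, let $N\to\infty$, and then let $\gamma\to0$. This gives $3|\G_\e|\le\S$.
\end{proofof}

\begin{proofof}{Theorem \ref{main}}
For rational polygons this is the theorem of \cite{BGKT}. For the others we prove the statement on any irrational flat surface with $3\P>\S$, and apply it to the double of $Q$.

By Theorem \ref{connections} and Proposition \ref{rays}, there is a pole which has a dense orbit and is a limit of initial directions of connections. Some finite piece of its orbit is $\delta/3$-dense. By continuity, there is an initial direction $p$ of a connection whose orbit is $\delta/2$-dense. If the connection has length $t$, then $T_{(0,t)}p=\iota T_{(0,t)}p=T_{(0,-t)}p$, so the orbit of $p$ is closed. For small $x\ne0$, the orbit of $T_{(x,0)}p$ is closed as well, avoids all cone points, and is $\delta$-dense.
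\end{proofof}

\begin{proofof}{Corollary \ref{examples}}
The angles of an $n$-gon add up to $(n-2)\pi$. If $j$ of them are right angles, then $\P\ge j\pi$ and $\S\le(2n-4-j)\pi$. So $3\P>\S$ as soon as $j\ge(n-1)/2$, which proves (1). In (3) we have $\P\ge\pi$ and $\S<3\pi$.

In (2), suppose that there are $j$ angles $\pi/2$, $j'$ angles $3\pi/2$, and two further angles with sum $\sigma$. The angle sum gives $(j-j')\pi=2\sigma$. Hence $3\P-\S\ge3(j-j')\pi-2\sigma=4\sigma>0$.

In (4) we may assume that $Q$ is irrational. Divide its double by the central symmetry. The quotient is an irrational flat surface with two cone points of angle $\pi$, and its other cone angles add up to $(n-2)\pi\le4\pi$. So $3\P>\S$, and closed geodesics are dense in its unit tangent bundle. Their lifts to the double are closed and dense.
\end{proofof}

\section{Extensions}

As the last proof shows, density passes to finite branched covers. It therefore holds in every polygon which is tiled, by reflections, by one satisfying $3\P>\S$. Isosceles triangles are examples, and so are hexagons with an axis of symmetry which crosses two sides.

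One would like to prove density in every polygon with a right angle, and we have not done so. The first cases left open have $3\P=\S$. They include the general quadrilateral with one right angle and the general triangle with an angle $\pi/4$. The bound $3|\G_\e|\le\S$ was proved without using irrationality, and it remains valid if some removable points are declared singular. In this generality it is sharp. Take the square and declare three corners singular. By parity, an orbit from the fourth corner cannot return to it without first meeting one of the other three. Here almost every pole is good for small $\e$, and $\S=3\P$. To go further by this method, one would have to use irrationality in the estimate of the mass itself.

\end{document}
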